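# Learning High-Dimensional Markov Networks of Bounded Treewidth: Agnostic Rates in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The problem of estimating an arbitrary discrete distribution as accurately as the best Markov network of treewidth $k$ is considered. The Chow-Liu algorithm solves it for $k=1$, but finding the best network is NP-hard for every $k\ge2$. It is shown that this obstacle disappears when the estimate may lie outside the model class. A deterministic algorithm based on mixing over the intermediate steps of exact inference is proposed. For $n$ observations of $d$ variables on an alphabet of size $r$, it runs in time $(dr)^{O(k)}\mathrm{poly}(n)$. On every data sequence, its total log-loss exceeds that of any treewidth-$k$ Bayesian network with $\Delta$ parameters by at most $\frac{\Delta}{2}\log(4n)+O(k^2d\log^2d)$, and the coefficient of $\log n$ is optimal. From $\widetilde O(dr^{k+1}/\epsilon)$ samples of any distribution, it produces an estimate whose KL-divergence is within $\epsilon$ of that of the best treewidth-$k$ model. This sample size is optimal up to logarithmic factors. In addition, under a standard cryptographic assumption, a minor-closed family of graphs is shown to be efficiently learnable if and only if its treewidth is bounded.

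## 1. Introduction

Graphical models describe a distribution on many variables through interactions among a few variables at a time (Lauritzen, 1996). Models of small treewidth, also called thin junction trees, have few parameters and admit exact inference by dynamic programming. Forests are the models of treewidth one.

Real data are rarely generated by such a model. A useful learning guarantee should therefore hold for every source, and should compare the estimate with the best model in the class. Such a guarantee is called *agnostic*. For forests it is available because Chow and Liu (1968) reduced maximum likelihood (ML) estimation to a spanning tree problem. Building on this, Tan, Anandkumar and Willsky (2011) proved that a thresholded Chow-Liu estimate is *risk consistent*: its divergence from an arbitrary source approaches that of the best forest, at a rate nearly proportional to $d/n$. They named graphs beyond forests as a direction for further work.

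The ML route is closed at the next step. Finding the ML network of treewidth $k$ is NP-hard for every $k\ge2$, even to within a constant factor of the likelihood (Srebro, 2003). Efficient algorithms for this class have therefore assumed that the source is essentially in the class, assumed knowledge of the graph, or recovered only a small fraction of the attainable gain in likelihood.

In this paper, we show that none of these concessions is needed for density estimation. We give a polynomial-time algorithm that predicts as well as the best treewidth-$k$ model, on any source and at nearly the optimal rate. The algorithm is *improper*: it returns a distribution that can be evaluated and sampled exactly, but it never selects a graph.

### 1.1 Main Contributions

Our first and main result is a regret bound for individual sequences (Theorem 2). The algorithm, called $\mathsf{RevMix}$, assigns a probability to each observation before seeing it. Its total log-loss is at most that of any treewidth-$k$ model, plus the usual penalty $\frac12\log n$ per parameter, plus terms that do not grow with $n$. The bound holds for all graphs and all parameter values at once. It needs no positivity, no lower bound on edge strengths, no degree bound and no tuning parameter.

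Secondly, we obtain an agnostic risk bound, in expectation and with high probability (Theorem 3). The divergence of the best model enters with coefficient exactly one, and the excess risk is $\widetilde O(dr^{k+1}/n)$. A lower bound shows that this is optimal up to logarithmic factors (Theorem 5). The result covers polytrees of bounded in-degree with unknown skeleton. To our knowledge, no polynomial-time agnostic learner with vanishing excess risk was known for treewidth two, for any polynomial sample size.

Thirdly, we determine how far such a guarantee extends. For planar graphs, the same algorithm attains any fixed excess risk *per variable* (Theorem 6). A constant bound on the *total* excess risk is cryptographically hard for every minor-closed family of unbounded treewidth (Theorem 7).

### 1.2 Related Work

Sharp finite-sample analyses of the Chow-Liu algorithm were given by Daskalakis and Pan (2021) and Bhattacharyya et al. (2023). The latter also showed that selecting a near-optimal tree for a general source takes $\Omega(d^2/\epsilon^2)$ samples. For treewidth $k$, Karger and Srebro (2001) recover a fraction $1/(8^kk!(k+1)!)$ of the optimal gain in log-likelihood over the independent model. Narasimhan and Bilmes (2004) learn a thin junction tree when the source is one and satisfies a strong connectivity condition. Chechetka and Guestrin (2007) allow slight misspecification, which their bound multiplies by a polynomial in $d$. ML estimation of polytrees is NP-hard to approximate (Dasgupta, 1999), and Choo et al. (2024) learn them when the source is a polytree with known skeleton.

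The closest work is that of Bhattacharyya et al. (2024). They run exponential weights over graph structures, and implement it in the cases where weighted structures can be counted. These cases are trees, orientations of a *known* chordal skeleton, and networks whose moral graph has a bounded vertex cover. Their efficient improper agnostic learners use $\widetilde O(d^4/\epsilon^4)$ samples for fixed alphabet and in-degree, and they leave unknown chordal and polytree skeletons unresolved. Our result covers all of these classes with unknown skeleton and $\widetilde O(d/\epsilon)$ samples. The statistical rate itself is classical for a mixture over all graphs (Barron, 1987). The contribution here is to attain it in polynomial time.

The components of our algorithm are known. We use the estimator of Krichevsky and Trofimov (1981), the arc reversal of Shachter (1986) and the Soft-Bayes update of Orseau et al. (2017). The analysis uses shallow decompositions (Bodlaender, 1988), which Delcher et al. (1996) had already exploited for logarithmic-time inference on a known tree. Context-tree weighting (Willems et al., 1995) is the model for competing with exponentially many structures through local mixtures.

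Several other ideas are related. Training the intermediate steps of a computation on their own losses appears in inference machines (Ross et al., 2011) and gated linear networks (Veness et al., 2021). Turning a chain-rule derivation into an algorithm is reminiscent of Abo Khamis et al. (2017). That a larger hypothesis class can remove NP-hardness goes back to Pitt and Valiant (1988). What we add is a single polynomial-size network that tracks exact inference on every graph of treewidth $k$, at a total cost nearly linear in $d$.

### 1.3 Organization of Paper

Section 2 fixes notation and states the problem, and Section 3 describes the algorithm. The regret bound is given in Section 4. Section 5 contains the risk bounds and the lower bound on sample complexity. Graph families of unbounded treewidth are treated in Section 6, and Section 7 concludes. The theorems are proved in the appendices.

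## 2. Preliminaries and Problem Formulation

Let $V=\{1,\dots,d\}$ and $\mathcal X=\{1,\dots,r\}$, where $d,r\ge2$, and let $1\le k\le d-1$. For $x\in\mathcal X^d$ and $B\subseteq V$, we write $x_B$ for the coordinates in $B$, and $x_{<t}$ for $(x_1,\dots,x_{t-1})$. Logarithms are natural and $D(\cdot\|\cdot)$ is the KL-divergence. The letter $C$ denotes a universal constant, and $\widetilde O$ hides logarithmic factors.

A distribution *factorizes* on an undirected graph if it is a product of nonnegative functions on the cliques. A graph has *treewidth* at most $k$ if it is a subgraph of a chordal graph whose cliques have at most $k+1$ vertices. Let $\mathcal D_k$ be the set of distributions on $\mathcal X^d$ that factorize on some graph of treewidth at most $k$.

We work with the directed description of this class. For a directed acyclic graph (DAG) $G$ on $V$ with parent sets $\pi(v)$, let $\mathcal D(G)$ be the set of distributions
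$$Q(x)=\prod_{v\in V}Q(x_v\mid x_{\pi(v)}).$$
The number of free parameters is
$$\Delta(G):=\sum_{v\in V}(r-1)\,r^{|\pi(v)|}.$$
The *moral graph* of $G$ is obtained by making each set $\{v\}\cup\pi(v)$ a clique. Let $\mathcal G_k$ be the set of DAGs whose moral graph has treewidth at most $k$. For $G\in\mathcal G_k$ we have $|\pi(v)|\le k$ and $\Delta(G)\le dr^{k+1}$. It is standard that $\mathcal D_k=\bigcup_{G\in\mathcal G_k}\mathcal D(G)$ (Lauritzen, 1996).

The class $\mathcal G_k$ contains every polytree of in-degree at most $k$. Moreover, a DAG with in-degree at most $j$ and a skeleton of treewidth $w$ has a moral graph of treewidth less than $(w+1)(j+1)$. To see this, add to each bag of a tree decomposition the parents of its members. This covers DAGs with chordal skeleton, for which $w\le j$.

### 2.1 Problem Statement

We consider two problems. In the *sequential* problem, arbitrary vectors $\mathbf x_1,\mathbf x_2,\ldots\in\mathcal X^d$ arrive one at a time. In round $s$, the learner chooses a distribution $Q_s$ that depends only on $\mathbf x_1,\dots,\mathbf x_{s-1}$. Its *regret* relative to a distribution $Q$ is
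$$\mathrm{Reg}_n(Q):=\sum_{s=1}^n\log\frac{Q(\mathbf x_s)}{Q_s(\mathbf x_s)}.$$

In the *statistical* problem, $\mathbf x_1,\dots,\mathbf x_n$ are i.i.d. from an arbitrary unknown distribution $P$, and the learner returns a distribution $P^*$. As in Tan et al. (2011), its *risk* is
$$\mathcal R_n(P^*):=D(P\|P^*)-\min_{Q\in\mathcal D_k}D(P\|Q).$$
In both problems, the returned distributions must be efficient to evaluate and to sample, in the sense of Kearns et al. (1994). When sampling, we count drawing a uniform integer from a given range as one step.

## 3. The Learning Algorithm: $\mathsf{RevMix}$

The algorithm predicts the coordinates of a vector in the order $1,\dots,d$. This order is arbitrary and need not be related to any graph. At *stage* $t$, the coordinates $x_{<t}$ have been revealed.

A *kernel* at stage $t$ has a *head* $v\ge t$ and a *parent set* $B\subseteq\{t,\dots,d\}\setminus\{v\}$. It is a positive function on $\mathcal X^d$ that depends only on $x_v$, $x_B$ and $x_{<t}$, and sums to one over $x_v$. Once $x_{<t}$ is known, a kernel is a table with $r^{|B|+1}$ entries. It remains a kernel at every later stage up to $v$, with the revealed vertices deleted from its parent set.

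Let $f$ and $g$ be kernels at the same stage, with distinct heads $u$ and $v$ and parent sets $B$ and $B'$. Suppose that $v\notin B$, and put $E=(B\cup B')\setminus\{u\}$. The *reversal* of $(f,g)$ is the pair
$$g'(x):=\sum_{x_u}f(x)g(x),\qquad f'(x):=\frac{f(x)g(x)}{g'(x)}. \tag{1}$$
This is Bayes' rule. Since $f$ does not depend on $x_v$, the function $g'$ is a kernel with head $v$ and parent set $E$. The function $f'$ is a kernel with head $u$ and parent set $E\cup\{v\}$. Moreover,
$$f'g'=fg. \tag{2}$$

Put $K:=6(k+1)$. The algorithm maintains a fixed network with two kinds of nodes.

- There is a *base estimator* for each $v\in V$ and each $B\subseteq V\setminus\{v\}$ with $|B|\le k$. It holds a stage-1 kernel with head $v$ and parent set $B$.
- There is a *unit* for each label $(t,\ell,v,B)$ with $1\le t\le v\le d$, $1\le\ell\le d^2$, $B\subseteq\{t,\dots,d\}\setminus\{v\}$ and $|B|\le K$. It holds a stage-$t$ kernel with head $v$ and parent set $B$.

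The pair $(t,\ell)$ is the *layer* of a unit, and layers are ordered lexicographically. The *inputs* of layer $(t,\ell)$ are the base estimators and the units of earlier layers whose heads are at least $t$. They are regarded as kernels at stage $t$.

Consider all inputs of layer $(t,\ell)$, together with all kernels obtained by reversing an ordered pair of these inputs. Those with head $v$ and parent set contained in $B$ are the *candidates* of the unit $(t,\ell,v,B)$. The list of candidates depends only on the labels. It is nonempty, because it includes the base estimator for $(v,\emptyset)$. Each unit keeps a weight $w_h$ for each candidate $h$, initially equal to one.

Round $s$ consists of the following steps.

1. Set the base estimator for $(v,B)$ to
$$\kappa_{v,B}(x):=\frac{\nu(x_v,x_B)+1/2}{\nu(x_B)+r/2},$$
where $\nu$ counts occurrences among $\mathbf x_1,\dots,\mathbf x_{s-1}$.

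2. Go through the layers in order. For each unit, form the mixture $\bar q:=\sum_hw_hh\big/\sum_hw_h$ of its candidates and round it as follows. Let $M_s:=r(s+1)^2$. For each value of the conditioning coordinates, put
$$q(a):=\frac{\lceil(M_s-r)\bar q(a)\rceil}{M_s}\quad(2\le a\le r),\qquad q(1):=1-\sum_{a\ge2}q(a).$$
The kernel held by the unit is $q$.

3. Call $(t,d^2,t,\emptyset)$ the *output unit* of stage $t$, and denote its kernel by $q_t$. Predict
$$Q_s(x):=\prod_{t=1}^dq_t(x).$$

4. Observe $\mathbf x_s$. For every unit $q$ and each of its candidates $h$, update
$$w_h\leftarrow w_h\cdot\frac12\left(1+\frac{h(\mathbf x_s)}{q(\mathbf x_s)}\right). \tag{3}$$

For the statistical problem, the algorithm returns $P^*:=\frac1n\sum_{s=1}^nQ_s$.

Each $q_t$ is a conditional distribution of $x_t$ given $x_{<t}$, so $Q_s$ is a probability distribution. The rounding keeps the numbers short. Since each ceiling adds less than one, it satisfies
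$$q\ge\bigl(1-(s+1)^{-2}\bigr)\bar q\qquad\text{and}\qquad q\ge1/M_s. \tag{4}$$

**Proposition 1 (Complexity of $\mathsf{RevMix}$).** *Every unit has at most $N:=12d^{2K+8}$ candidates. The first $n$ rounds take time $(dr)^{O(k)}\mathrm{poly}(n)$. Within the same time, each of $Q_1,\dots,Q_n$ and $P^*$ can be evaluated exactly at a given point, or sampled.*

**Proof.** There are at most $d^{K+4}$ units and $d^{k+1}$ base estimators, so the network has $U\le2d^{K+4}$ nodes. A unit has at most $U+2U^2\le N$ candidates.

The kernels are computed only at the prefix that has actually been revealed. A reversal at stage $t$ sums over a coordinate $u\ge t$, so it never requires an earlier table at a different prefix. Each candidate table thus takes $O(r^{K+2})$ operations. One pass through the stages takes $(dr)^{O(k)}$ operations. It evaluates $Q_s(x)$, or samples from $Q_s$ coordinate by coordinate, and it supplies the values needed in (3). For $P^*$, we average over $s$ or draw $s$ uniformly.

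Finally, entries of inputs are rationals with $O(\log M_n)$ bits, and entries of candidates have $O(r\log M_n)$ bits. Weights are products of at most $n$ such numbers, and mixtures combine at most $N$ terms. Exact arithmetic therefore takes polynomial time. ∎

## 4. Regret for Individual Sequences

In this section, no assumption of any kind is made on the data.

### 4.1 Regret Bound for Treewidth $k$

**Theorem 2 (Regret of $\mathsf{RevMix}$).** *For every $n\ge1$, every sequence $\mathbf x_1,\dots,\mathbf x_n$, every $G\in\mathcal G_k$ and every $Q\in\mathcal D(G)$,*
$$\mathrm{Reg}_n(Q)\le\frac{\Delta(G)}2\log(4n)+Ck^2d\log^2d. \tag{5}$$

### 4.2 Interpretation of Result

The first term in (5) is the cost of learning the parameters. Even when $G$ is known, no method has worst-case regret below $(1-o(1))\frac{\Delta(G)}2\log n$ as $n\to\infty$ (Rissanen, 1984). The algorithm attains this for every $G\in\mathcal G_k$ simultaneously. In particular, it adapts to sparse graphs without a regularization sequence. Combined with arithmetic coding, it is a polynomial-time universal code for all treewidth-$k$ sources.

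The second term is the cost of not knowing the graph, and it depends on neither $n$ nor $r$. A Bayesian mixture over all of $\mathcal G_k$ would pay $\log|\mathcal G_k|=O(kd\log d)$, using exponential time. Polynomial time is thus bought with a factor $O(k\log d)$ in this term alone.

There is no conflict with the NP-hardness of ML estimation. The weights of different units need not agree on a common graph, and $Q_s$ may predict better than every member of $\mathcal D_k$.

The exponent $O(k)$ in the running time is probably necessary. A noisy parity of $k$ uniform bits, together with its label, belongs to $\mathcal D_k$, and an accurate density estimate predicts the label. This task is conjectured to require time $d^{\Omega(k)}$ (see Klivans and Meka, 2017). We have not optimized the constant in the exponent.

### 4.3 Proof Idea

Suppose first that $G$ were known. We could then compute the conditional law of $x_t$ given $x_{<t}$ by exact inference, using a sequence of reversals. For example, let $G$ be $1\leftarrow3\to2$. Reversing the kernels for $x_3$ and for $x_1$ given $x_3$ yields a prediction of $x_1$, and a kernel for $x_3$ given $x_1$. After $x_1$ is revealed, a second reversal yields a prediction of $x_2$.

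The key observation is that each intermediate result is a conditional distribution of a coordinate that will be observed by the end of the round. It therefore has its own log-loss. A unit can learn, from this loss alone, to do as well as every way of producing its kernel from earlier ones. There are only $N$ such ways, so the unit pays $O(\log N)$ in total over all rounds.

A unit may produce a kernel quite different from the one that inference on $G$ would give. This does no harm. By (2), a reversal preserves the product of the two kernels pointwise, whatever those kernels are. Hence the total log-loss changes only by the regrets of the units along the way, and these regrets add without amplification.

It remains to bound the number of reversals, for a graph that is unrelated to the order of prediction. We first use $O(kd)$ reversals to convert $G$ to a network of depth $O(k\log d)$. Each coordinate can then be predicted with $O(k\log d)$ further reversals. Multiplying $O(kd\log d)$ reversals by $\log N=O(k\log d)$ gives the second term in (5).

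## 5. Risk Consistency

We now let the data be i.i.d. from an arbitrary distribution $P$ on $\mathcal X^d$.

### 5.1 Order of the Risk

**Theorem 3 (Agnostic Risk Bound).** *For every $P$ and every $n\ge1$, the output of $\mathsf{RevMix}$ satisfies*
$$\mathbb E\,D(P\|P^*)\le\min_{G\in\mathcal G_k}\left\{\min_{Q\in\mathcal D(G)}D(P\|Q)+\frac{\Delta(G)\log(4n)}{2n}\right\}+\frac{Ck^2d\log^2d}{n}. \tag{6}$$
*Moreover, for every $\delta\in(0,1)$, with probability at least $1-\delta$,*
$$\mathcal R_n(P^*)\le\frac{Cdr^{k+1}}{n}\log^3\frac{ndr}{\delta}. \tag{7}$$

The bound (7) does not follow from (6) by Markov's inequality, because the risk of an improper estimate can be negative. It relies on a second-order term supplied by the update (3). Van der Hoeven et al. (2023) use a similar device to obtain high-probability bounds from sequential predictors.

### 5.2 The High-Dimensional Setting

The constants above are universal, so $d$, $r$, $k$ and $P$ may all vary with $n$. Solving (7) for $n$ gives the following.

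**Corollary 4 (Risk Scaling Law).** *Let $\epsilon,\delta\in(0,1)$. If*
$$n\ge C\,\frac{dr^{k+1}}{\epsilon}\log^3\frac{dr^{k+1}}{\epsilon\delta},$$
*then for every $P$ we have $\mathcal R_n(P^*)\le\epsilon$ with probability at least $1-\delta$.*

For $k=1$, Tan et al. (2011) obtained a risk of order $O_p(d\log d/n^{1-\gamma})$ for every $\gamma>0$, assuming lower bounds on the pairwise probabilities and on the mutual information of the edges. For fixed $r$ and $k$, (6) gives expected risk $O(d(\log n+\log^2d)/n)$ without those assumptions. Its rate in $n$ is $(\log n)/n$ even when the source is far from the class.

The estimate can also answer conditional queries. To estimate the law of $x_A$ given $x_B$, run the algorithm with an order that lists $B$ first and $A$ next. The corresponding conditional of $P^*$ is then computable exactly. By the chain rule, its divergence from the true conditional, averaged over $x_B$, is at most $D(P\|P^*)$.

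### 5.3 Lower Bounds on Sample Complexity

The next bound is proved by a standard Bayesian argument, and it holds even when the graph is known.

**Theorem 5 (Lower Bound on the Risk).** *For every estimator $\widehat P$ based on $n$ samples,*
$$\sup_{P\in\mathcal D_k}\mathbb E\,D(P\|\widehat P)\ge\frac{(d-k)\,r^{k+1}}{6(n+r^{k+1})}.$$

For $k\le d/2$ and small $\epsilon$, expected risk $\epsilon$ therefore requires $\Omega(dr^{k+1}/\epsilon)$ samples. An unknown graph, a misspecified model and the restriction to polynomial time together cost only logarithmic factors.

## 6. Graphs of Unbounded Treewidth

Planar graphs, such as grids, can have treewidth of order $\sqrt d$. They can nevertheless be handled if the risk is measured per variable. Let $\mathcal D_{\rm pl}$ be the set of distributions that factorize on some planar graph on $V$.

**Theorem 6 (Average Risk for Planar Models).** *For every $\epsilon\in(0,1)$ there is a $k=O(\epsilon^{-2}\log^2r)$ such that, for every $P$, the output of $\mathsf{RevMix}$ satisfies*
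$$\frac1d\,\mathbb E\,D(P\|P^*)\le\frac1d\inf_{Q\in\mathcal D_{\rm pl}}D(P\|Q)+\epsilon+\frac{C\bigl(r^{k+1}\log(4n)+k^2\log^2d\bigr)}{n}.$$

For fixed $\epsilon$ and $r$, this is a polynomial-time scheme that needs only $O(\log^2d)$ samples.

The normalization by $d$ cannot be dropped. Call a family of graphs *efficiently learnable* if some algorithm has the following property. Given samples from any binary distribution $P$, it runs in time $\mathrm{poly}(d,1/\epsilon)$ and returns a polynomial-time sampler for a distribution $P^*$. With probability at least $1/2$, we have $D(P\|P^*)\le\inf_QD(P\|Q)+\epsilon$, where $Q$ ranges over distributions that factorize on a graph in the family.

A signature scheme is *unique* if, under each public key, every message has exactly one accepted signature. It is *secure* if no polynomial-time algorithm with access to a signing oracle can sign a new message with non-negligible probability. Secure unique schemes exist under standard number-theoretic assumptions (Micali et al., 1999; Lysyanskaya, 2002).

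**Theorem 7 (Dichotomy for Minor-Closed Families).** *Assume that a secure unique signature scheme exists. Then a minor-closed family of graphs is efficiently learnable if and only if its treewidth is bounded.*

The positive direction is Corollary 4. The negative direction is a planar version of a known reduction from signature forgery (De et al., 2015; Risteski and Vuong, 2026).

## 7. Conclusion

We showed that the agnostic guarantee of the Chow-Liu algorithm extends to every fixed treewidth, in polynomial time and at a nearly optimal rate, provided that the estimate need not be a graphical model. The method learns the steps of inference directly and never searches for a graph.

Several questions remain. One is whether the term $k^2d\log^2d$ can be reduced to $kd\log d$. Another is whether a single estimate can answer all marginal queries, since ours must be retrained when the order changes. Finally, the network is far too large for practical use, and it would be valuable to know how much of it can be pruned.

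## Appendix A. Proof of Theorem 2

A superscript $s$ indicates the kernel used in round $s$. We first bound the regret of each node. We then show that the network can follow any sequence of reversals, and finally construct a short sequence for each $G\in\mathcal G_k$.

### A.1 Regret of the Nodes

**Lemma 8 (Regret of a Unit).** *Let $h$ be a candidate of a unit $q$, and put $z_s:=\log\bigl(h^s(\mathbf x_s)/q^s(\mathbf x_s)\bigr)$. Then*
$$\sum_{s=1}^n\bigl(z_s+2\log\cosh(z_s/2)\bigr)\le2\log(2N).$$
*In particular, $\sum_sz_s\le2\log(2N)$.*

**Proof.** In round $s$, the update (3) multiplies the total weight of the unit by $\frac12\bigl(1+\bar q^s(\mathbf x_s)/q^s(\mathbf x_s)\bigr)$. By (4), this factor is at most $(1-(s+1)^{-2})^{-1}$. The product of these bounds over all $s\ge1$ is $2$, so the total weight never exceeds $2N$. The weight of $h$ after $n$ rounds is
$$\prod_{s=1}^n\frac{1+e^{z_s}}2=\prod_{s=1}^ne^{z_s/2}\cosh(z_s/2).$$
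Taking logarithms proves the claim. ∎

The next bound is classical (Krichevsky and Trofimov, 1981). We include a proof to fix the constants.

**Lemma 9 (Regret of a Base Estimator).** *For every conditional distribution $p(x_v\mid x_B)$,*
$$\sum_{s=1}^n\log\frac{p(\mathbf x_{s,v}\mid\mathbf x_{s,B})}{\kappa^s_{v,B}(\mathbf x_s)}\le\frac{(r-1)r^{|B|}}2\log(4n).$$

**Proof.** Fix a value of $x_B$ that occurs in $m\ge1$ rounds, and let $x_v=a$ in $m_a$ of them. Put $F(j):=\prod_{i=0}^{j-1}(i+\frac12)$. On these rounds, the product of the estimates is $\prod_aF(m_a)\big/\prod_{i=0}^{m-1}(i+\frac r2)$. The product of the values of $p$ is at most $\prod_a(m_a/m)^{m_a}$.

The sequence $\phi(j):=\log(F(j)/j^j)$ has $\phi(0)=0$, and its increments
$$\phi(j+1)-\phi(j)=-1-\int_0^{1/2}\log\Bigl(1-\frac{y^2}{(j+1/2)^2}\Bigr)dy$$
decrease in $j$. So $\phi$ is subadditive, which gives $\prod_a(m_a/m)^{m_a}\le\prod_aF(m_a)/F(m)$. The regret on these rounds is therefore at most
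$$\sum_{i=0}^{m-1}\log\frac{i+r/2}{i+1/2}\le\log r+\frac{r-1}2\sum_{i=1}^{m-1}\frac1{i+1/2}\le\log r+\frac{r-1}2\log m.$$
Since $\log r\le(r-1)\log2$, this is at most $\frac{r-1}2\log(4n)$. Now sum over the values of $x_B$. ∎

### A.2 Following a Schedule

A *schedule* for a DAG $G$ is a sequence of moves on a list of sets. It starts at stage $1$ with $B_v=\pi(v)$ for all $v$. At stage $t$, the list consists of sets $B_v\subseteq\{t,\dots,d\}\setminus\{v\}$ for $v\ge t$. There are two kinds of moves.

- *Reverse $(u,v)$.* This is allowed for distinct $u,v\ge t$ with $v\notin B_u$. Put $E=(B_u\cup B_v)\setminus\{u\}$, then replace $B_v$ by $E$ and $B_u$ by $E\cup\{v\}$.
- *Reveal $t$.* This is allowed if $B_t=\emptyset$. Delete $t$ from every set and pass to stage $t+1$.

We require that all $d$ vertices are revealed, that no set ever has more than $K$ elements, and that each stage has fewer than $d^2$ reversals.

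**Lemma 10 (Telescoping Identity).** *Suppose that $G$ has in-degree at most $k$ and has a schedule with $m$ reversals. Then there is a list $\mathcal J$ of $2m+d$ pairs $(q,h)$, each consisting of a unit and one of its candidates, such that for every round $s$ and every $x\in\mathcal X^d$,*
$$\log\frac{\prod_v\kappa^s_{v,\pi(v)}(x)}{Q_s(x)}=\sum_{(q,h)\in\mathcal J}\log\frac{h^s(x)}{q^s(x)}. \tag{8}$$
*The list depends only on the schedule.*

**Proof.** We follow the schedule while keeping a node $f_v$ of the network for each vertex $v$. At stage $t$ we maintain two properties.

- For $v<t$, the node $f_v$ is the output unit of stage $v$.
- For $v\ge t$, the node $f_v$ is an input of the next layer to be used. It has head $v$, and its parent set at stage $t$ is contained in $B_v$.

Initially, take $f_v=\kappa_{v,\pi(v)}$.

Suppose the next move is the $\ell$-th reversal of stage $t$, applied to $(u,v)$. Since $v\notin B_u$, the pair $(f_u,f_v)$ can be reversed as in (1). Let $h_u$ and $h_v$ be the resulting kernels, with heads $u$ and $v$. Their parent sets are contained in the new sets $B_u$ and $B_v$. They are therefore candidates of the units $q_u'=(t,\ell,u,B_u)$ and $q_v'=(t,\ell,v,B_v)$, respectively.

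Replace $f_u$ and $f_v$ by these units, and append $(q_u',h_u)$ and $(q_v',h_v)$ to $\mathcal J$. By (2), the old product $f_uf_v$ equals $h_uh_v$. So the logarithm of the product of all $d$ kept nodes decreases by exactly $\log(h_u/q_u')+\log(h_v/q_v')$.

Suppose the next move reveals $t$. Then $f_t$ has an empty parent set and is an input of layer $(t,d^2)$. It is thus a candidate of the output unit $q_t$. Append $(q_t,f_t)$ to $\mathcal J$ and replace $f_t$ by $q_t$. The logarithm of the product decreases by $\log(f_t/q_t)$.

Both moves preserve the two properties. The product starts at $\prod_v\kappa_{v,\pi(v)}$ and ends at $Q_s$, so summing the decrements gives (8). ∎

### A.3 Constructing a Short Schedule

Fix $G\in\mathcal G_k$ with moral graph $\Gamma$. Below, "ancestor" and "descendant" refer to an auxiliary rooted forest $T$ on $V$. Let $A(v)$ be the set of proper ancestors of $v$ that are adjacent in $\Gamma$ to $v$ or to a descendant of $v$. Put $L:=2(k+1)(1+\log_2d)$.

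**Lemma 11 (Shallow Forest).** *There is a rooted forest $T$ on $V$ with the following properties. Every edge of $\Gamma$ joins a vertex to one of its ancestors. Every vertex has fewer than $L$ proper ancestors. Finally, $|A(v)|\le K-1$ for all $v$.*

**Proof.** We use the balanced separator property of treewidth (Cygan et al., 2015, Chapter 7). For every $Z\subseteq V$, there is a set of at most $k+1$ vertices whose removal from $\Gamma$ leaves at most $|Z|/2$ vertices of $Z$ in each component.

For a connected set $Y$, let $\partial Y$ be the set of its neighbors outside $Y$. We recursively build a tree on each connected set $Y$ with $|\partial Y|\le4(k+1)$, starting with the components of $\Gamma$. Choose separators $S_1$ for $Z=Y$ and $S_2$ for $Z=\partial Y$, and put $S=(S_1\cup S_2)\cap Y$. This set is nonempty, since otherwise $Y$ would lie in one component of $\Gamma-S_1$.

Let $Y'$ be a component of $\Gamma[Y\setminus S]$. It lies in one component of $\Gamma-S_1$, so $|Y'|\le|Y|/2$. Every vertex of $\partial Y'$ outside $S_1\cup S_2$ belongs to $\partial Y$, and lies in the component of $\Gamma-S_2$ that contains $Y'$. Hence
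$$|\partial Y'|\le2(k+1)+|\partial Y|/2\le4(k+1),$$
and the recursion applies to $Y'$. Arrange $S$ as a path starting at the root, and hang the trees of all the sets $Y'$ from its last vertex.

An edge inside $Y$ either meets $S$ or lies in one set $Y'$. This gives the first property by induction. There are at most $1+\log_2d$ levels of recursion, each contributing at most $2(k+1)$ vertices to a path from the root. This gives the second. For $v\in S$, all descendants of $v$ lie in $Y$. So $A(v)\subseteq\partial Y\cup(S\setminus\{v\})$, which gives the third. ∎

Let $\Gamma^+$ be the graph that joins each $v$ to every vertex of $A(v)$. We record three facts.

- **(F1)** $\Gamma$ is a subgraph of $\Gamma^+$.
- **(F2)** A root has $A(v)=\emptyset$. If $u$ is the immediate ancestor of $v$, then $A(v)\subseteq A(u)\cup\{u\}$.
- **(F3)** Each set $\{v\}\cup A(v)$ is a clique of $\Gamma^+$.

The first two are immediate from Lemma 11 and the definition of $A$. For (F3), let $a,b\in A(v)$, with $a$ a proper ancestor of $b$. Then $a$ is adjacent in $\Gamma$ to a descendant of $b$, so $a\in A(b)$.

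**Lemma 12 (Short Schedules).** *Every $G\in\mathcal G_k$ has a schedule with at most $d(K+L)$ reversals.*

**Proof.** The schedule has two phases.

*Phase 1: making the network shallow.* This phase takes place at stage $1$ and ends with $B_v\subseteq A(v)$ for all $v$. Fix a topological order $\prec$ of $G$. We keep a set $W$ of unprocessed vertices, initially $V$, such that for every $v\in W$:

- **(I1)** $B_v\subseteq W$, and every element of $B_v$ precedes $v$ in $\prec$;
- **(I2)** $\{v\}\cup B_v$ is a clique of $\Gamma^+$.

Both conditions hold initially, the second by (F1).

Choose $u\in W$ with no proper descendant in $W$. Every neighbor of $u$ in $\Gamma^+$ that lies in $W$ then belongs to $A(u)$. Let $v_1\prec\dots\prec v_j$ be the vertices of $W$ whose sets contain $u$. By (I1) and (I2),
$$u\prec v_1,\qquad B_u\subseteq A(u),\qquad\{v_i\}\cup B_{v_i}\subseteq A(u)\cup\{u\}\quad\text{for all }i.$$
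Reverse $(u,v_1),\dots,(u,v_j)$ in this order.

We claim that just before the $i$-th reversal, $B_u\subseteq A(u)\cap W$ and all elements of $B_u$ precede $v_i$. This holds for $i=1$. If it holds for $i$, then $v_i\notin B_u$, so the reversal is allowed. The set $E=(B_u\cup B_{v_i})\setminus\{u\}$ lies in $A(u)\cap W$, and all of its elements precede $v_i$. The new set $B_u=E\cup\{v_i\}$ therefore satisfies the claim for $i+1$.

The new set $B_{v_i}=E$ satisfies (I1) and does not contain $u$. It satisfies (I2) by (F3), because $\{v_i\}\cup E\subseteq A(u)$.

After these $j\le|A(u)|$ reversals, we have $B_u\subseteq A(u)$, and no set indexed by $W$ contains $u$. Remove $u$ from $W$. Conditions (I1) and (I2) still hold, and $B_u$ does not change again in this phase. Repeat until $W$ is empty. Every new set lies in some $A(u)$, so it has fewer than $K$ elements. The number of reversals is at most $\sum_u|A(u)|\le\min\{dK,\binom d2\}$.

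*Phase 2: revealing the vertices.* Suppose we are at stage $t$, with $B_v\subseteq A(v)$ for all $v\ge t$. Let $u_1,\dots,u_j$ be the proper ancestors of $t$, listed from the nearest to the root. For $i=1,\dots,j$, reverse $(u_i,t)$ if $u_i\in B_t$, and otherwise do nothing.

We claim that $B_t\subseteq A(u_i)\cup\{u_i\}$ before step $i$, and $B_t\subseteq A(u_i)$ after it. The first inclusion follows from (F2), applied to the bound $B_t\subseteq A(t)$ when $i=1$ and to the second inclusion for $i-1$ otherwise. If $u_i\notin B_t$, the second inclusion is immediate.

If $u_i\in B_t$, then $u_i>t$ and $B_{u_i}\subseteq A(u_i)$. Since $t$ is a descendant of $u_i$, it is not in $B_{u_i}$, so the reversal is allowed. It produces
$$B_t\subseteq A(u_i),\qquad B_{u_i}\subseteq A(u_i)\cup\{t\}.$$
Both sets have at most $K$ elements, and the claim follows.

At the end, $B_t=\emptyset$ by (F2); this also covers the case $j=0$. Reveal $t$. Deleting $t$ from all sets restores $B_v\subseteq A(v)$ for every $v\ge t+1$.

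Each stage of Phase 2 uses at most $\min\{L,d-1\}$ reversals. Thus no stage has more than $\binom d2+d-1<d^2$ reversals, and the total is at most $d(K+L)$. ∎

### A.4 Completion of the Proof

Apply Lemma 10 to the schedule of Lemma 12. Evaluate (8) at $\mathbf x_s$ and sum over $s$ to get
$$\mathrm{Reg}_n(Q)=\sum_{v\in V}\sum_{s=1}^n\log\frac{Q(\mathbf x_{s,v}\mid\mathbf x_{s,\pi(v)})}{\kappa^s_{v,\pi(v)}(\mathbf x_s)}+\sum_{(q,h)\in\mathcal J}\sum_{s=1}^n\log\frac{h^s(\mathbf x_s)}{q^s(\mathbf x_s)}. \tag{9}$$
By Lemma 9, the first sum is at most $\frac12\Delta(G)\log(4n)$. By Lemma 8, the second is at most $2|\mathcal J|\log(2N)$. Finally,
$$|\mathcal J|\le2d(K+L)+d=O(kd\log d),\qquad\log(2N)=O(k\log d).$$
This proves (5). ∎

## Appendix B. Proof of Theorem 3

Let $\mathbb E_s$ denote expectation given $\mathbf x_1,\dots,\mathbf x_{s-1}$. All kernels of round $s$ are determined by these samples. For any $Q$ with $D(P\|Q)<\infty$, convexity of the divergence gives
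$$n\bigl(D(P\|P^*)-D(P\|Q)\bigr)\le\sum_{s=1}^n\mathbb E_s\log\frac{Q(\mathbf x_s)}{Q_s(\mathbf x_s)}. \tag{10}$$
Taking expectations and applying Theorem 2 proves (6).

For (7), choose $G\in\mathcal G_k$ so that $\mathcal D(G)$ contains a best approximation to $P$ in $\mathcal D_k$. Within $\mathcal D(G)$, the divergence is minimized by $Q(x)=\prod_vP(x_v\mid x_{\pi(v)})$. Take this $Q$, and let $\mathcal J$ be the list used in (9). These choices depend on $P$ but not on the samples.

By (8), the right side of (10) splits as in (9), with each summand replaced by its conditional expectation. We bound each of the $d+|\mathcal J|$ resulting sums with failure probability $\delta':=\delta/(d+|\mathcal J|)$. Put $\Lambda:=2\log M_n$ and $\lambda:=1/(4+2\Lambda)$.

*Units.* Fix $(q,h)\in\mathcal J$ and define $z_s$ as in Lemma 8. In the first $n$ rounds, all base estimators and units take values in $[1/M_n,1]$. By (1), all candidates take values in $[1/M_n^2,1]$. Hence $|z_s|\le\Lambda$.

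For $y\ge0$ we have $\tanh y\ge y/(1+y)$, and comparing derivatives gives $\log\cosh y\ge y^2/(2+2y)$. Thus $2\log\cosh(z_s/2)\ge\lambda z_s^2$, and Lemma 8 yields
$$\sum_s(z_s+\lambda z_s^2)\le2\log(2N).$$
Next, $e^{-y-y^2}\le1-y$ for $|y|\le1/2$, and $|\lambda z_s|\le1/2$. Therefore
$$\mathbb E_s\exp(-\lambda z_s-\lambda^2z_s^2)\le\exp(-\lambda\,\mathbb E_sz_s).$$
It follows that $\exp\bigl(\lambda\sum_s(\mathbb E_sz_s-z_s-\lambda z_s^2)\bigr)$ has mean at most one. By Markov's inequality, with probability at least $1-\delta'$,
$$\sum_s\mathbb E_sz_s\le2\log(2N)+\lambda^{-1}\log(1/\delta'). \tag{11}$$

*Base estimators.* Fix $v$, and abbreviate $p=P(x_v\mid x_{\pi(v)})$ and $\kappa^s=\kappa^s_{v,\pi(v)}$. Put $y_s:=\log\bigl(p(\mathbf x_s)/\kappa^s(\mathbf x_s)\bigr)$ and
$$\eta_s:=\frac12\sum_{x_{\pi(v)}}P(x_{\pi(v)})\sum_{x_v}\bigl(\sqrt p-\sqrt{\kappa^s}\bigr)^2.$$
Then $\mathbb E_se^{-y_s/2}=1-\eta_s\le e^{-\eta_s}$. As above, with probability at least $1-\delta'$,
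$$\sum_s\eta_s\le\frac12\sum_sy_s+\log(1/\delta').$$

To pass from $\eta_s$ to $\mathbb E_sy_s$, we use the elementary inequality
$$\tau\log\tau-\tau+1\le\bigl(3+\max\{\log\tau,0\}\bigr)(\sqrt\tau-1)^2,\qquad\tau\ge0.$$
To verify it, write $\tau=\sigma^2$ and use $\log\sigma\le\sigma-1$. For $\sigma\le1$, the left side is at most $(2\sigma+1)(\sigma-1)^2$. For $\sigma\ge1$, the left side minus $(\sigma-1)^2\log\tau$ equals $2(2\sigma-1)\log\sigma-\sigma^2+1$, which is at most $3(\sigma-1)^2$.

Take $\tau=p/\kappa^s\le M_n$, multiply by $P(x_{\pi(v)})\kappa^s$ and sum. This gives $\mathbb E_sy_s\le2(3+\log M_n)\eta_s\le2\eta_s/\lambda$. Together with Lemma 9, we get, with probability at least $1-\delta'$,
$$\sum_s\mathbb E_sy_s\le\lambda^{-1}\left(\frac{(r-1)r^{|\pi(v)|}}2\log(4n)+2\log(1/\delta')\right). \tag{12}$$

*Combining the bounds.* By (10), (11), (12) and a union bound, with probability at least $1-\delta$,
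$$n\,\mathcal R_n(P^*)\le\lambda^{-1}\left(\frac{\Delta(G)}2\log(4n)+(2d+|\mathcal J|)\log\frac1{\delta'}\right)+2|\mathcal J|\log(2N).$$
Here $\lambda^{-1}=O(\log(nr))$, $|\mathcal J|=O(kd\log d)$, $\log(1/\delta')=O(\log(d/\delta))$ and $\log(2N)=O(k\log d)$. Since $\Delta(G)\le dr^{k+1}$ and $k^2\le r^{k+1}$, this proves (7). ∎

## Appendix C. Proof of Theorem 5

Let $(x_1,\dots,x_k)$ be uniform on $\mathcal X^k$. Given that it equals $b$, let the remaining coordinates be independent, with $x_v\sim\theta_{v,b}$. Every such distribution lies in $\mathcal D_k$. Draw the vectors $\theta_{v,b}$ independently and uniformly from the simplex. It suffices to bound the Bayes risk under this prior.

The Bayes estimator is the posterior mean of $P$. The vectors $\theta_{v,b}$ remain independent under the posterior, so this estimator replaces each by its posterior mean $\bar\theta_{v,b}$. The Bayes risk is therefore
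$$\sum_{v>k}\sum_br^{-k}\,\mathbb E\,D(\theta_{v,b}\|\bar\theta_{v,b}).$$

Suppose that $b$ occurs in $m$ samples. The posterior of $\theta_{v,b}$ is Dirichlet, with parameters $\alpha_a\ge1$ summing to $\alpha_0=m+r$. Let $\psi$ be the digamma function and put $\rho(y):=\psi(y+1)-\log y$. The standard bounds on $\psi$ give $\frac1{2y}-\frac1{12y^2}\le\rho(y)\le\frac1{2y}$. The posterior expectation of $D(\theta_{v,b}\|\bar\theta_{v,b})$ equals
$$\sum_{a=1}^r\frac{\alpha_a}{\alpha_0}\rho(\alpha_a)-\rho(\alpha_0)\ge\frac{5r/12-1/2}{\alpha_0}\ge\frac r{6(m+r)}.$$
Since $\mathbb E\,m=n/r^k$, Jensen's inequality bounds the mean of the last expression below by $r^{k+1}/(6(n+r^{k+1}))$. Averaging over $b$ and summing over $v>k$ completes the proof. ∎

## Appendix D. Proof of Theorem 6

We use the division theorem of Frederickson (1987). There is a universal constant $c_0$ with the following property. For every planar graph on $V$ and every integer $m\ge c_0$, the set $V$ is covered by sets $Y_j$ of size at most $m$, such that each edge lies within one of them and $\sum_j|Y_j|\le d+c_0d/\sqrt m$.

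Let $Q$ factorize on a planar graph, and take such a cover. Let $I_j$ be the set of vertices that belong to $Y_j$ only. Put $S_j=Y_j\setminus I_j$ and $S=\bigcup_jS_j$. A vertex that lies in $i\ge2$ of the sets satisfies $i\le2(i-1)$, so
$$|S|\le\sum_j|S_j|\le2c_0d/\sqrt m.$$
Every clique that meets $I_j$ lies in $Y_j$. Hence
$$Q(x)=Q(x_S)\prod_jQ(x_{I_j}\mid x_{S_j}),$$
where conditionals on null events are defined arbitrarily. Define
$$Q'(x):=r^{-|S|}\prod_j\Bigl(r^{-|S_j|}\sum_{y\in\mathcal X^{S_j}}Q(x_{I_j}\mid y)\Bigr).$$
This is a product of distributions on disjoint blocks of at most $m$ variables, so $Q'\in\mathcal D_k$ for $k=\min\{m,d\}-1$.

Keeping only the term $y=x_{S_j}$ in each sum gives $Q'\ge r^{-4c_0d/\sqrt m}\,Q$ pointwise. Consequently,
$$D(P\|Q')\le D(P\|Q)+\frac{4c_0d\log r}{\sqrt m}.$$
Choose $m=O(\epsilon^{-2}\log^2r)$ so that the last term is at most $\epsilon d$, and apply (6). ∎

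## Appendix E. Proof of Theorem 7

A family of bounded treewidth is efficiently learnable by Proposition 1 and Corollary 4.

Now let the family be minor-closed with unbounded treewidth. Graphs that exclude a fixed planar minor have bounded treewidth (Robertson and Seymour, 1986). The family therefore contains every planar graph.

Fix a public key of the signature scheme, with messages in $\{0,1\}^b$, where $b$ is the security parameter. Write the verification algorithm as a circuit whose inputs are a message and a signature. By replacing wire crossings with crossover gadgets, convert it in polynomial time to a planar circuit with gates of fan-in at most two (Goldschlager, 1977).

Insert a copy gate after each two-input gate to carry its outgoing wires, so that each two-input gate has degree three. Its two incoming wires are then consecutive in the planar drawing. An edge between their sources can be drawn alongside them without creating a crossing. After adding these edges, we have a planar graph in which each gate forms a clique with its inputs.

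Associate a binary variable with each input and each gate. Let $P$ be uniform on the assignments that are consistent with all gates and have output one. Then $P$ is proportional to a product of indicator functions on cliques, so it factorizes on this planar graph. By uniqueness of signatures, its support is in bijection with the set of messages. A sample from $P$ can thus be produced by requesting the signature of a uniform message and evaluating the circuit.

Suppose the family were efficiently learnable, and run the learner on such samples with $\epsilon=1$. With probability at least $1/2$, it returns a sampler for a distribution $P^*$ with $D(P\|P^*)\le1$. Let $Z$ be the set of assignments in the support of $P$ whose message was not requested. Only polynomially many messages were requested, so $P(Z)\ge1/2$ for large $b$. The data processing inequality gives
$$1\ge D(P\|P^*)\ge P(Z)\log\frac1{P^*(Z)}-\log2.$$
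Hence $P^*(Z)\ge1/(4e^2)$. One draw from $P^*$ therefore contains a valid signature of a new message with constant probability, which contradicts security. ∎
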